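# Explicit Extractors for Polynomial Sources of Every Constant Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** A degree-$d$ source is the output of a polynomial map of degree $d$ on a uniformly random input. For every constant $d$ and every fixed finite field, including $\mathbb F_2$, we construct a polynomial-time extractor for degree-$d$ sources of length $n$ and min-entropy $\mathrm{polylog}(n)$. Over $\mathbb F_2$ this was known only for $d\le2$. For $d\ge3$, the best construction required min-entropy $n-\tilde\Omega(\sqrt{\log n})$. As consequences, we extract from $\mathrm{NC}^0$-samplable sources of polylogarithmic min-entropy, from $\mathrm{AC}^0$-samplable sources of min-entropy $n^{o(1)}$, and from images of varieties over $\mathbb F_2$. With quasipolynomial preprocessing, we reach the optimal min-entropy $O(\log n)$.

## 1. Introduction

Let $F=\mathbb F_q$. A **degree-$d$ source** on $F^n$ is a random variable $X=P(y)$, where $y$ is uniform on $F^m$ and every coordinate of $P:F^m\to F^n$ has total degree at most $d$. The number $m$ of inputs is unrestricted. An **extractor** with error $\varepsilon$ for a class of sources is a single function whose output on every source in the class is within statistical distance $\varepsilon$ of uniform. Logarithms and min-entropy $H_\infty$ are in base 2.

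Cohen and Tal [CT] proved that low-degree polynomials are constant on large affine subspaces. They used this to show that, over any finite field, affine extractors also extract from sets *defined* by a few low-degree equations. For sets *parametrized* by low-degree polynomials there is no such reduction: the image of a quadratic map can be large and contain no affine plane [ACGLR, CGG]. We solve the parametrized problem, using a randomized form of the Cohen–Tal argument as one ingredient.

### Previous results

Dvir, Gabizon and Wigderson [DGW] introduced polynomial sources and constructed extractors over large fields. Ben-Sasson and Gabizon [BG] handled linear min-entropy over sufficiently large fields of constant size. Neither method applies to $\mathbb F_2$. To our knowledge, the best min-entropy requirements of explicit extractors over $\mathbb F_2$ were as follows.

| Sources | Previous best | This paper |
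|---|---|---|
| degree 1 | $O(\log n)$, Li [Li23] | no improvement |
| degree 2 | $\mathrm{polylog}(n)$, Chandrasekaran, Goodman and Zuckerman [CGZ] | $\mathrm{polylog}(n)$ |
| constant degree $d\ge3$ | $n-\tilde\Omega(\sqrt{\log n})$, Chattopadhyay, Goodman and Gurumukhani [CGG] | $\mathrm{polylog}(n)$ |
| constant locality $d\ge3$ | about $\sqrt n$ [DW, Vio, Li16] | $\mathrm{polylog}(n)$ |
| samplable in $\mathrm{AC}^0$ | $n^{1/3+\alpha}$ for any $\alpha>0$ [CGZ] | $n^{o(1)}$ |

### New results

**Theorem 1.** There is an absolute constant $C$ such that the following holds for all sufficiently large $n$, all prime powers $q\le n$, all $d\ge1$, and all $k$ with
$$(\log n)^{Cd^3}\le k\le n\log q.$$
There is an extractor for degree-$d$ sources on $\mathbb F_q^n$ of min-entropy at least $k$ that runs in deterministic time $n^{O(1)}$, outputs $\lfloor k^{1/(Cd^3)}\rfloor$ bits, and has error at most $1/n$.

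The degree may therefore grow up to a constant multiple of $(\log n/\log\log n)^{1/3}$. Larger fields and smaller errors are handled by padding the source with zeros.

**Theorem 2.** For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all fixed $q,d$ and all large $n$, there is a one-bit extractor with error $\varepsilon$ for degree-$d$ sources on $\mathbb F_q^n$ of min-entropy at least $C_\varepsilon\log n$. It runs in polynomial time given a string of $O(\log^{3d+2}n)$ bits, and this string can be found deterministically in time $2^{O(\log^{3d+2}n)}$.

This min-entropy is optimal up to the constant, because every Boolean function on $\mathbb F_2^n$ is constant on an affine subspace of dimension $\Omega(\log n)$ (see [CT]).

**Corollary 3.** For all large $n$ there are polynomial-time extractors with error $O(1/n)$ for each of the following classes of sources on $\{0,1\}^n$.

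1. Sources of min-entropy $(\log n)^{O(d^3)}$ in which each bit is a depth-$d$ decision tree on a common uniform input. These include all $d$-local sources.
2. Sources of min-entropy $2^{O((\log n)^{3/4}(\log\log n)^{1/4})}$ sampled by constant-depth circuits of polynomial size.
3. Sources $P(y)$ of min-entropy $(c+1)(\log n)^{O(d^4)}$, where $\deg P\le d$ and $y$ is uniform on the zero set in $\mathbb F_2^m$ of $c$ polynomials of degree at most $d$.

Sources of the third kind were studied over large fields in [GVJZ]. When $P$ is the identity, better bounds are known [LZ].

### The idea

We follow the framework of Chattopadhyay and Zuckerman [CZ] and Li [Li16]: produce polynomially many bits, most of which are almost $t$-wise independent, and then apply a resilient function. To produce these bits, one hashes the source using a seed taken from the source itself. The difficulty is that the seed and the source are correlated. In degree 1, linearity resolves this. In degree 2, [CGZ] use the Cohen–Tal theorem together with the fact that a derivative of a quadratic source is affine. That fact has no counterpart in degree 3.

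We use a different mechanism. On a Boolean cube of dimension $a$, all values of $P$ lie in a linear space of dimension at most $(a+1)^d$. A rank condenser is injective on that *whole space* for all but a few seeds. It therefore does not matter which vertex of the cube supplied the seed.

This lets us compute short hashes $A,B$ that are injective along directions in which a much longer hash $Y$ is constant. Along these directions $A$ and $B$ are low-degree polynomials, so they have short descriptions. Conditioning on those descriptions makes $(A,B)$ exactly independent of $Y$ and leaves entropy on both sides. Tools for independent sources then finish the proof.

## 2. Preliminaries

Elements of finite fields are encoded as bit strings, and strings are padded with zeros when necessary. The **bias** of a random bit $Z$ is $|\mathbb E(-1)^Z|$.

Write $H_\infty^\theta(M\mid T)\ge h$ if
$$\mathbb E_{\tau\sim T}\sum_z\big(\Pr[M=z\mid T=\tau]-2^{-h}\big)_+\le\theta .$$
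When $h$ is at most the length of $M$, the inner sum is the distance from the conditional law of $M$ to the nearest law of min-entropy at least $h$. When $h$ equals the length of $M$, we say that $M$ is **$\theta$-uniform given $T$**. By convexity, the bound is preserved if part of $T$ is forgotten.

**Chain rule.** If $H_\infty^\theta(M\mid T)\ge h$ and $T'$ takes at most $2^\lambda$ values, then for every $s\ge0$,
$$H_\infty^{\theta+2^{-s}}(M\mid T,T')\ge h-\lambda-s.$$

To see this, note that the pairs $(\tau,\tau')$ with $\Pr[\tau'\mid\tau]<2^{-\lambda-s}$ have total probability at most $2^{-s}$. The remaining pairs contribute at most
$$\sum_{z,\tau,\tau'}(\Pr[z,\tau,\tau']-2^{-h}\Pr[\tau])_+\le\sum_{z,\tau}(\Pr[z,\tau]-2^{-h}\Pr[\tau])_+\le\theta.$$

The proof of Theorem 1 uses three published results, together with deterministic construction of finite fields [Sho].

**Fact A (Warning's second theorem [War]).** A nonempty zero set in $F^m$ of $c$ polynomials of degree at most $d$ has density at least $q^{-cd}$.

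**Fact B (strong seeded extractors [GUV]).** There is a constant $C_0\ge1$ with the following property. If $\delta\le1/2$ and $C_0\log(N/\delta)\le\sigma\le\mu\le N/4$, there is a polynomial-time function $E:\{0,1\}^N\times\{0,1\}^\sigma\to\{0,1\}^\mu$ such that $E(M,V)$ is $\delta$-uniform given $V$ whenever $H_\infty(M)\ge4\mu$ and $V$ is uniform and independent of $M$.

**Fact C (Li [Li16], building on [CZ]).** There are constants $c_0,\beta>0$ such that, for large $D$ and $c_0\log^{21}D\le t\le D$, there is a polynomial-time function $\mathrm{BF}:\{0,1\}^D\to\{0,1\}^{\lfloor t^\beta\rfloor}$ with the following property. Suppose that, outside a fixed set of at most $\sqrt D$ coordinates, every $t$ coordinates of $Z$ are $D^{-t-1}$-close to uniform. Then $\mathrm{BF}(Z)$ is $D^{-\beta}$-close to uniform.

We also need a correlation breaker with advice, an object due to Cohen [Coh] and Chattopadhyay, Goyal and Li [CGL]. The exact form below is proved in the appendix.

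**Lemma 4.** There is a constant $C_1$ such that, if $\eta\le1/2$ and
$$C_1\ell v^2(\ell+\log(N/\eta))\le\kappa\le N,$$
there is a polynomial-time function $\mathrm{CB}:\{0,1\}^N\times\{0,1\}^\kappa\times\{0,1\}^\ell\to\{0,1\}$ with the following property. Consider at most $v$ triples $(B_j,W_j,\alpha_j)$, where the $\alpha_j$ are fixed and distinct. Suppose that $(B_j)_j$ is independent of $(W_j)_j$, that $H_\infty(B_1)\ge\kappa$, and that $W_1$ is uniform. Then $\bigoplus_j\mathrm{CB}(B_j,W_j,\alpha_j)$ has bias at most $\eta$.

## 3. Polynomial maps on cubes

Put $R(a)=(a+1)^d$. A map $f$ from $\{0,1\}^a$ to an $F$-vector space has **degree at most $d$** if
$$f(u)=\sum_{|I|\le d}v_I\prod_{i\in I}u_i$$
for some vectors $v_I$. Its image spans a space of dimension at most $R(a)$. By Möbius inversion, it is determined by its values at the points of Hamming weight at most $d$, and there are at most $R(a)$ such points.

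An **$a$-cube** in $F^m$ is a map $\phi(u)=y+\sum_i u_ig_i$ on $\{0,1\}^a$. If $\deg P\le d$, then $P\circ\phi$ has degree at most $d$. In a **uniform** cube, $y,g_1,\dots,g_a$ are independent and uniform, so the vertices are uniform and pairwise independent. Hence, for any function $\Psi$ whose value at a uniform point has min-entropy at least $h$, a uniform cube satisfies
$$\Pr[\Psi\circ\phi\text{ is not injective}]\le2^{2a-1-h}.\tag{1}$$

### 3.1 A hash with few bad seeds

We use the folded Wronskian rank condenser of Forbes and Shpilka [FS] and Guruswami and Kopparty [GK]. Identify $x\in F^n$ with the polynomial $p_x(Z)=\sum_{j=0}^{n-1}x_jZ^j$. Let $K$ be a finite extension of $F$, with a fixed element $\gamma$ of multiplicative order at least $n$. For $s\in K$, define the $F$-linear map
$$L_{s,a}(x)=\big(p_x(\gamma^js)\big)_{0\le j<R(a)}\in K^{R(a)}.$$

**Lemma 5.** If $f:\{0,1\}^a\to F^n$ is injective and has degree at most $d$, then $L_{s,a}\circ f$ is injective for all but at most $nR(a)$ seeds $s\in K$.

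*Proof.* The span of the image of $f$ has dimension $\rho\le R(a)$. Choose a basis of it consisting of monic polynomials $p_1,\dots,p_\rho$ with distinct degrees $e_1,\dots,e_\rho<n$. The polynomial
$$\det\big(p_l(\gamma^jZ)\big)_{0\le j<\rho,\ 1\le l\le\rho}$$
has degree at most $\sum_l e_l\le n\rho$. Its coefficient in degree $\sum_l e_l$ is the Vandermonde determinant of the distinct elements $\gamma^{e_l}$, so it is nonzero. Whenever $s$ is not a root, $L_{s,a}$ is injective on the span. ∎

The next lemma gives a min-entropy guarantee with no error term. This is what allows a *fixed* set of bad coordinates in Fact C.

**Lemma 6.** Let $X=P(y)$ be a degree-$d$ source with $H_\infty(X)\ge2a+1$. Then $H_\infty(L_{s,a}(X))\ge a-3$ for all but at most $2nR(a)$ seeds $s\in K$.

*Proof.* Call $s$ bad if $L_{s,a}(X)$ takes some value $z$ with probability greater than $2^{3-a}$. Fix a bad $s$ and let $\phi$ be a uniform $a$-cube. The number of $u$ with $L_{s,a}(P(\phi(u)))=z$ has mean $\mu>8$ and variance at most $\mu$. By Chebyshev's inequality, it is at most 1 with probability at most $\mu/(\mu-1)^2<1/4$. By (1), $P\circ\phi$ is injective with probability at least $3/4$.

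Thus, with probability at least $1/2$, the map $P\circ\phi$ is injective but $L_{s,a}\circ P\circ\phi$ is not. For each fixed $\phi$, Lemma 5 shows that this happens for at most $nR(a)$ seeds. Summing over the bad seeds proves the lemma. ∎

### 3.2 A randomized Cohen–Tal lemma

Cohen and Tal grow a subspace one direction at a time, using the fact that the admissible directions form a large variety. We choose these directions at random in a way that keeps every vertex uniform. The result plays the role that "quadratic conditioning" plays in [CGZ], in every degree.

**Lemma 7.** Let $G:F^m\to F^c$ have degree at most $d$, and let $a\ge0$ and $b\ge1$. There is a distribution on cubes
$$\phi(u,w)=y+\sum_{i=1}^au_ig_i+\sum_{j=1}^bw_jh_j$$
with the following properties.

1. $G(\phi(u,w))=G(\phi(u,0))$ for all $u,w$.
2. For every fixed $w$, the cube $\phi(\cdot,w)$ is a uniform $a$-cube.
3. The probability of any event is at most $q^{cdbR(a+b)}$ times its probability for a uniform $(a+b)$-cube.

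*Proof.* Choose $y,g_1,\dots,g_a$ uniformly. Suppose $h_1,\dots,h_{l-1}$ have been chosen. For $z\in F^m$, let $\pi_l(z)$ be the table of values of $G$ on the cube with base point $z$ and directions $g_1,\dots,g_a,h_1,\dots,h_{l-1}$. Choose $y'$ uniformly from the fiber
$$V_l(y)=\{z:\pi_l(z)=\pi_l(y)\},$$
and put $h_l=y'-y$.

The equality $\pi_l(y+h_l)=\pi_l(y)$ lets us delete the last nonzero coordinate of $w$ without changing $G(\phi(u,w))$. Repeating this proves property 1.

Each table $\pi_l(z)$ is a map of degree at most $d$, so it is determined by at most $R(a+b)$ fixed entries. Hence $V_l(y)$ is a nonempty zero set of at most $cR(a+b)$ polynomials of degree at most $d$. By Fact A, its density is at least $q^{-cdR(a+b)}$. Relative to the uniform distribution, the density of $(y,g,h_1,\dots,h_l)$ is
$$\rho_l=\prod_{j=1}^l\frac{\mathbf 1[\pi_j(y+h_j)=\pi_j(y)]}{|V_j(y)|/q^m}.$$
Taking $l=b$ proves property 3.

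For property 2, fix the directions $g,h_1,\dots,h_{l-1}$. The table $\pi_l(y)$ contains both $\pi_j(y)$ and $\pi_j(y+h_j)$ for every $j<l$. So $\rho_{l-1}$ depends on $y$ only through $\pi_l(y)$. Conditioned on the directions and on this table, $y$ is therefore uniform on its fiber, just as $y'$ is. It follows that
$$(y+h_l,g,h_1,\dots,h_{l-1})\quad\text{and}\quad(y,g,h_1,\dots,h_{l-1})$$
have the same law. Deleting the last nonzero coordinate of $w$ thus preserves the law of $\phi(\cdot,w)$. Finally, $\phi(\cdot,0)$ is uniform by construction. ∎

## 4. From one polynomial source to independent sources

### 4.1 Parameters and hashes

Let $C_2$ be a sufficiently large absolute constant, and set
$$t=\lfloor k^{1/(C_2d^3)}\rfloor,\qquad r=t^3,\qquad\eta=2^{-t^2}.$$
Taking $C\ge23C_2$ in Theorem 1 gives $t\ge\log^{22}n$. In particular, $d$ and $\log q$ are at most $t$.

Let $K_0$ be the smallest extension of $F$ whose size $D$ is at least $\max(n^7,n^{1/\beta})$, with $\beta$ as in Fact C. Then $D=n^{O(1)}$. Let $K_1$ be the extension of $F$ of size $D^{R(3r+3)}$, identified $F$-linearly with $K_0^{R(3r+3)}$.

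For each $i\in K_0$, define four functions of the input $x$:
$$\begin{aligned}
S_i&=L_{i,\,3r+3}(x)\in K_1,&\qquad Y_i&=L_{i,\,3a+3}(x),\\
A_i&=L_{S_i,\,2r}(x),&\qquad B_i&=L_{S_i,\,r+b}(x).
\end{aligned}$$
The first row uses the field $K_0$ and is linear in $x$. The second row uses $K_1$, with a seed computed from $x$. Writing $n_A,n_B,n_Y$ for the bit lengths of $A_i,B_i,Y_i$, the remaining parameters are defined in this order:
$$J=2^{\lceil C_0\log(4n_A)\rceil},\qquad\kappa=t^6J^2,\qquad b=4\kappa+tn_A+r,$$
$$\lambda=t(n_A+n_B)R(b),\qquad a=\lambda+b+r.$$
There is no circularity, since $n_A$ depends on neither $a$ nor $b$, and $n_B$ does not depend on $a$.

Let $c$ be the number of $F$-coordinates in $t$ pairs $(S_i,Y_i)$. With absolute implied constants,
$$n_A,J,\kappa,b\le t^{O(d)},\qquad n_B,\lambda,a\le t^{O(d^2)},\qquad n_Y,c,R(3a+3)\le t^{O(d^3)}.$$
We can therefore choose $C_2$ so that all these quantities are at most $k\le n^2$, and
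$$k\ge cdbR(a+b)\log q+6(a+b)+7.\tag{2}$$

Both fields can be constructed in deterministic time $n^{O(1)}$ [Sho]. In either field, fewer than $n^2/2$ elements have order less than $n$, so $\gamma$ can be found by search. All four hashes are thus computable in polynomial time.

Now fix a degree-$d$ source $X=P(y)$ with $H_\infty(X)\ge k$, and evaluate the hashes at $X$. Call $i\in K_0$ **good** if
$$H_\infty(S_i)\ge3r\quad\text{and}\quad H_\infty(Y_i)\ge3a.$$
By Lemma 6 and (2), at most $4n^3\le\sqrt D$ indices are not good.

### 4.2 Decoupling

**Proposition 8.** Let $I\subseteq K_0$ have size at most $t$ and contain a good index $i$. There is a random variable $T$, jointly distributed with $X$, such that $(A_j,B_j)_{j\in I}$ is independent of $(Y_j)_{j\in I}$ given $T$, and
$$H_\infty^\eta(A_i\mid T)\ge r,\qquad H_\infty^\eta(B_i\mid T)\ge b,\qquad H_\infty^\eta(Y_i\mid T)\ge b.$$

*Proof.* Apply Lemma 7 to $G=(S_j\circ P,\,Y_j\circ P)_{j\in I}$, which has degree at most $d$ and at most $c$ coordinates. Sample the cube $\phi$, and independently sample uniform $u\in\{0,1\}^a$ and $w\in\{0,1\}^b$. By property 2, we may realize the source as $X=P(\phi(u,w))$.

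**Independence.** By property 1, all $S_j$ and $Y_j$ with $j\in I$ are functions of $(\phi,u)$. For fixed $(\phi,u)$ the seeds $S_j$ are fixed, so the map
$$\psi:\ w\longmapsto(A_j,B_j)_{j\in I}$$
is a linear map applied to $P(\phi(u,w))$. It has degree at most $d$, and can therefore be described by $\lambda$ bits.

Set $T=(\phi,\psi)$, where $\psi$ denotes the entire map. This is a function of $(\phi,u)$. Given $T$, the string $w$ is still uniform and independent of $u$. Also, given $T$, the tuple $(A_j,B_j)_j$ is a function of $w$, and $(Y_j)_j$ is a function of $u$. This proves independence.

**Entropy of $Y_i$.** The cube $\phi(\cdot,0)$ is uniform and $H_\infty(Y_i)\ge3a$. By (1), the map $u\mapsto Y_i$ is injective except with probability $2^{-a}$. Thus $H_\infty^{2^{-a}}(Y_i\mid\phi)\ge a$. By the chain rule, conditioning also on $\psi$ leaves entropy $a-\lambda-r=b$, with error $2^{-a}+2^{-r}\le\eta$.

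**Entropy of $B_i$.** Write $u=(u',u'')$ with $u'\in\{0,1\}^r$. Consider two events, both determined by $(\phi,u'')$.

- The map $P\circ\phi$ is injective. By (1), property 3 and (2), this fails with probability at most $2^{-r}$.
- The map $u'\mapsto S_i$ is injective. For each $u''$, the cube $\phi((\cdot,u''),0)$ is uniform. By (1), this also fails with probability at most $2^{-r}$.

Fix $(\phi,u'')$ satisfying both. Apply Lemma 5 to the injective map
$$(u',w)\longmapsto P(\phi((u',u''),w))$$
on $\{0,1\}^{r+b}$. It gives a set of at most $nR(r+b)\le n^3$ bad seeds in $K_1$. *This set does not depend on $u'$.* Since $u'\mapsto S_i$ is injective, $S_i$ is bad with probability at most $n^32^{-r}$ over $u'$.

When $S_i$ is not bad, the hash with this seed is injective on the whole $(u',w)$-cube, and in particular on the slice given by the actual value of $u'$. So $w\mapsto B_i$ is injective except with overall probability $(2+n^3)2^{-r}\le\eta$. This injectivity is determined by $T$, and $w$ is uniform given $T$. Hence $H_\infty^\eta(B_i\mid T)\ge b$.

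**Entropy of $A_i$.** Write $w=(w',w'')$ with $w'\in\{0,1\}^r$. Repeat the preceding argument, fixing $w''$ as well and applying Lemma 5 to the $2r$-dimensional cube of pairs $(u',w')$. It shows that $w'\mapsto A_i$ is injective except with probability $\eta$. Hence $H_\infty^\eta(A_i\mid T,w'')\ge r$, and we may forget $w''$. ∎

## 5. Proof of Theorem 1

We turn $(A_i,Y_i)$ into a short list of strings, one of which is nearly uniform, in the manner of Rao [Rao]. We then use $B_i$ to break the correlations among these strings.

Put $\sigma=\lceil C_0\log(2n^2/\eta)\rceil=O(t^2)$. For large $n$ we have $\log J\le\sigma\le r/8$. Fact B gives extractors
$$E_1:\{0,1\}^{n_A}\times[J]\to\{0,1\}^\sigma,\qquad E_2:\{0,1\}^{n^2}\times\{0,1\}^\sigma\to\{0,1\}^\kappa,$$
with errors $1/4$ and $\eta/2$ respectively.

Take $\mathrm{CB}$ from Lemma 4 with $N=n^2$, $v=tJ$ and advice length $\ell=O(\log n)$, enough to encode a pair in $K_0\times[J]$. The lemma requires $\kappa$ to be at least a quantity that is $O(t^5J^2)$, so our choice suffices. Define
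$$W_{i,s}=E_2\big(Y_i,E_1(A_i,s)\big),\qquad Z_i=\bigoplus_{s\in[J]}\mathrm{CB}\big(B_i,W_{i,s},(i,s)\big),$$
and
$$\mathrm{Ext}(x)=\mathrm{BF}\big((Z_i)_{i\in K_0}\big).$$
This function is computable in time $n^{O(1)}$.

**Claim.** If $|I|\le t$ and $I$ contains a good index $i$, then $\bigoplus_{j\in I}Z_j$ has bias at most $13\eta$.

*Proof.* Take $T$ from Proposition 8. For each value $\tau$ of $T$, let $Y^\tau$ be a law of min-entropy at least $b\ge4\kappa$ that is nearest to the conditional law of $Y_i$. Call a seed $z$ *useful for $\tau$* if $E_2(Y^\tau,z)$ is $\eta$-close to uniform. By Markov's inequality, at least half of all seeds are useful.

Fewer than $2^{4\sigma}\le2^{r/2}$ strings $A$ have the property that no $E_1(A,s)$ is useful. Otherwise the uniform distribution on these strings would contradict the error bound of $E_1$. Since $H_\infty^\eta(A_i\mid T)\ge r$, some $E_1(A_i,s)$ is useful except with probability $\eta+2^{-r/2}\le2\eta$. Let $s^*$ be the first such $s$, or 1 if there is none.

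Now condition on $T'=(T,(A_j)_{j\in I})$. This fixes $s^*$ and does not change the conditional law of $(Y_j)_j$. Given $T'$, the tuple $(W_{j,s})_{j\in I,s\in[J]}$ is a function of $(Y_j)_j$, so it is independent of $(B_j)_j$. Define two functions of $T'$.

- Let $e_W$ be the conditional distance of $W_{i,s^*}$ from uniform. Its expectation is at most $4\eta$: we pay $2\eta$ for the absence of a useful seed, $\eta$ for replacing $Y_i$ by $Y^\tau$, and $\eta$ for the extraction.
- Let $e_B$ be the conditional distance of $B_i$ from min-entropy $\kappa$. Since $b-tn_A-r\ge\kappa$, the chain rule gives $\mathbb E e_B\le\eta+2^{-r}\le2\eta$.

For each value of $T'$, modify the two independent tuples separately, by distances $e_W$ and $e_B$, so that $W_{i,s^*}$ is uniform and $B_i$ has min-entropy at least $\kappa$. Lemma 4 then applies to the at most $tJ$ triples $(B_j,W_{j,s},(j,s))$, with $(i,s^*)$ listed first. The original conditional bias is therefore at most $\eta+2e_W+2e_B$. Averaging gives $13\eta$. ∎

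By Fourier inversion, any $t$ bits $Z_i$ with good indices are within $2^t\cdot13\eta$ of uniform. This is at most $D^{-t-1}$, because $\eta=2^{-t^2}$ and $\log D=o(t)$. At most $\sqrt D$ indices are not good, and $c_0\log^{21}D\le t\le D$.

By Fact C, $\mathrm{Ext}(X)$ is within $D^{-\beta}\le1/n$ of uniform on $\lfloor t^\beta\rfloor$ bits. For sufficiently large $C$, this is at least the claimed output length. ∎

## 6. Proof of Theorem 2

We use two further results.

- For every $\varepsilon>0$ there is $t=t(\varepsilon)$ such that $t$-wise independent uniform signs fool every halfspace with error $\varepsilon/2$ [DGJSV].
- If every nonempty product of at most $t$ among $D$ random signs has expectation at most $\delta$ in absolute value, then their law is $D^t\delta$-close to a $t$-wise independent law [AGM].

Fix this $t$. Let $K$ be an extension of $F$ of size $D\in[n^7,n^8]$, and let $a=\lceil4(t+1)\log D\rceil$. We extract from min-entropy $3a=O_\varepsilon(\log n)$.

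We seek a function $g:K\times K^{R(a)}\to\{\pm1\}$ that passes the following tests. For every nonempty $I\subseteq K$ of size at most $t$, and all injective maps $f_i:\{0,1\}^a\to K^{R(a)}$ of degree at most $d$, require
$$\Big|\mathbb E_u\prod_{i\in I}g(i,f_i(u))\Big|\le2^{-a/4}.\tag{3}$$
Each $f_i$ is described by $O(R(a)^2\log D)$ bits. So there are at most $2^\Lambda$ tests, for an integer $\Lambda=O(\log^{2d+1}n)$.

Choose $g$ from the standard $2\Lambda t$-wise independent family given by polynomials over a binary field. Its members have descriptions of $O(\log^{3d+2}n)$ bits. In a fixed test, different values of $u$ involve disjoint sets of arguments of $g$. The $2^a$ products are therefore $2\Lambda$-wise independent uniform signs, and the $2\Lambda$-th moment of their average is at most $(2\Lambda2^{-a})^\Lambda$. By Markov's inequality, (3) fails with probability at most
$$(2\Lambda2^{-a/2})^\Lambda<2^{-\Lambda}.$$
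Some member of the family passes every test, and exhaustive search finds it within the stated time.

Output 1 if $\sum_{i\in K}g(i,L_{i,a}(x))>0$, and 0 otherwise.

For the analysis, write $X=P(\phi(u))$, where $\phi$ is a uniform $a$-cube and $u$ is uniform. By (1), $P\circ\phi$ is injective except with probability $2^{-a}$. Fix such a cube. By Lemma 5, $L_{i,a}\circ P\circ\phi$ is injective for all but $nR(a)=o(\sqrt D)$ indices $i$.

Since $2^{-a/4}\le D^{-t-1}$, the signs at the injective indices are $1/D$-close to $t$-wise independent. By the choice of $t$ and the central limit theorem, their sum exceeds $nR(a)$ with probability at least $1/2-\varepsilon/2-o(1)$. The same bound holds for the sum being below $-nR(a)$. In either event, the remaining signs cannot change the output. The error is thus at most $\varepsilon$ for large $n$. ∎

## 7. Proof of Corollary 3

**Part 1.** A depth-$d$ decision tree computes a polynomial of degree at most $d$ over $\mathbb F_2$, so Theorem 1 applies.

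**Part 2.** We follow Viola's random restriction argument [Vio]. Let $X=f(y)$ have min-entropy at least $k$. A *$p$-restriction* independently leaves each input free with probability $p$, and otherwise fixes it uniformly.

Håstad's switching lemma [Hås] says that, after a $p$-restriction, a DNF of width $w$ has decision tree depth greater than $d$ with probability at most $(7pw)^d$. Its standard iteration gives $p_0=(\log n)^{-O(1)}$ and $w=O(\log n)$ such that a $p_0$-restriction turns all outputs of $f$ into decision trees of depth at most $w$, except with probability $1/n$.

Apply a further restriction with $p_1=n^{-2/d}/(7w)$. Except with probability $2/n$ in total, the restricted source has degree at most $d$. Together, the two steps form a $p$-restriction with $p=p_0p_1$.

Let $y,y'$ be independent completions of this restriction. They are uniform and $(1-p)$-correlated. The hypercontractive small-set expansion inequality [OD, Chapter 9] gives
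$$\Pr[f(y)=f(y')]\le\sum_x\Pr[X=x]^{2/(2-p)}\le2^{-kp/2}.$$
Except with probability $2^{-kp/4}$, the restricted source therefore has collision probability at most $2^{-kp/4}$, and hence min-entropy at least $kp/8$.

Theorem 1 applies once $kp/8\ge(\log n)^{Cd^3}$. For this it suffices that
$$\log k\ge\frac{2\log n}{d}+Cd^3\log\log n+O(\log\log n).$$
Take $d=\lceil(\log n/\log\log n)^{1/4}\rceil$.

**Part 3.** Let $V=\{G=0\}$ have density $\rho>0$. Suppose the image under $P$ of a uniform point of $V$ has min-entropy at least $k$. Apply Lemma 7 to $G$ with $a=0$ and $b=\lceil(\log n)^{Cd^3}\rceil$, and condition on $\phi(0)\in V$. By properties 1 and 2, the whole cube lies in $V$ and each vertex is uniform on $V$.

In a uniform cube, two given vertices both lie in $V$ and have the same image with probability at most $\rho^22^{-k}$. By property 3, in our conditioned distribution $P\circ\phi$ fails to be injective with probability at most
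$$2^{cdbR(b)+2b-k}.$$
This is at most $1/n$ under the stated entropy bound. Whenever $P\circ\phi$ is injective, it generates a degree-$d$ source of min-entropy $b$ from a uniform point of $\mathbb F_2^b$. Theorem 1 applies to each such source. ∎

## 8. Remarks

For constant $d$, part 3 allows $k/\mathrm{polylog}(n)$ equations. Allowing $\omega(k)$ equations, even for $d=2$ and $k=n-1$, would prove a superlinear circuit lower bound. The reason is that a fiber of a circuit with $s$ gates is a one-to-one projection of the zero set of $s+1$ quadratics.

We do not obtain negligible error in polynomial time. We also leave open whether the preprocessing in Theorem 2 can be made polynomial, and whether Theorem 1 extends to degree $\log n$ and beyond.

## Appendix. Proof of Lemma 4

The construction is a variant of the alternating-extraction "flip-flop" of [Coh, CGL]. Put
$$\delta=\eta2^{-12\ell-4},\qquad\sigma=\lceil C_0\log(N/\delta)\rceil,\qquad\mu=20v\sigma,\qquad\nu=20v\mu.$$
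Choose $C_1$ so that $\kappa\ge5\ell\nu$. For $\rho\in\{\sigma,\mu,\nu\}$, let $E_\rho$ be the extractor of Fact B with input length $N$, seed length $\sigma$, output length $\rho$ and error $\delta$. Averaging Fact B over a random variable $T$ gives the following rule.

> **(∗)** Suppose $M,V$ are independent given $T$, that $H_\infty^\theta(M\mid T)\ge4\rho$, and that $V$ is $\theta'$-uniform given $T$. Then $E_\rho(M,V)$ is $(\theta+\theta'+\delta)$-uniform given $(T,V)$.

**Construction.** Write $\overline z$ for the first $\sigma$ bits of $z$. Begin with $V=E_\sigma(B,\overline W)$. Append to $\alpha$ its bitwise complement. For each of the resulting $2\ell$ bits $\xi$, perform a round of six steps, in the order listed:

1. $Q=E_\nu(W,V)$
2. $M^0=E_\mu(B,\overline Q)$
3. $G=E_\sigma(Q,\overline{M^0})$
4. $M^1=E_\mu(B,G)$
5. $G'=E_\sigma(Q,\overline{M^1})$
6. $V\leftarrow E_\sigma(M^\xi,G')$

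Output the first bit of the final $V$. After the initial step, the seed of every step is the first $\sigma$ bits of the preceding output.

**Analysis.** Run all copies in parallel, with subscripts indicating the copy. We maintain a transcript $T$, initially empty, given which $(B_j)_j$ and $(W_j)_j$ are independent. A variable is *on the $B$-side* if it is a function of $T$ and $(B_j)_j$, and similarly for the $W$-side. To *reveal* a variable is to append it to $T$. Revealing a variable on one side preserves conditional independence and does not change the conditional law of the other side.

We also maintain a set $\mathcal I$ of copies other than copy 1, initially empty. Before each step, the following invariants hold:

- The sources for that step are all on one side, and the seeds are all on the other.
- The seed of copy 1 is nearly uniform given $T$.
- The seeds of the copies in $\mathcal I$ are determined by $T$.

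During a step, reveal variables in this order.

- **(a)** If this is step 4 and $\xi_1=1$, reveal every $M^0_j$ in full.
- **(b)** Reveal the first $\sigma$ bits of this step's output for each copy in $\mathcal I$.
- **(c)** Reveal all seeds of this step.

The variables in (a) and (b) are on the source side, so revealing them does not affect the seed of copy 1. Provided its source has enough entropy, (∗) shows that its output is nearly uniform after (c). All outputs are now on the source side. The sources of successive steps alternate between the two sides, so the invariants are preserved.

At the end of a round with $\xi_1=1$, every copy with $\xi_j=0$ has had both $M_j^0$ and $G'_j$ revealed. Its new $V_j$ is determined by $T$, and we add it to $\mathcal I$. Because the advice strings are distinct and were extended by their complements, every copy $j\ne1$ eventually joins $\mathcal I$.

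It remains to check entropies and errors. Apart from (a), a step reveals at most $2v\sigma$ bits. A round therefore reveals at most $2v\mu$ bits, and the whole process reveals at most $\ell\nu/4$ bits. Apply the chain rule with $s=\sigma$, noting that $2^{-\sigma}\le\delta$.

- Both $B_1$ and $W_1$ retain entropy at least $\kappa-\ell\nu/4-\sigma\ge4\nu$.
- The string $Q_1$ is nearly uniform when created. Throughout its round it retains entropy at least $\nu-2v\mu-\sigma\ge4\sigma$.
- The string $M_1^{\xi_1}$ is nearly uniform when created. For either value of $\xi_1$, no revelation of type (a) occurs between its creation and step 6. It retains entropy at least $\mu-8v\sigma-\sigma\ge4\sigma$.

Suppose every earlier output of copy 1 was $\theta$-uniform when created. Then (∗) shows that the next one is $(2\theta+2\delta)$-uniform. After all $12\ell+1$ steps, the error is at most $2^{12\ell+2}\delta=\eta/4$. Thus the final $V_1$ is $\eta/4$-uniform given a transcript that determines every other final $V_j$. The XOR of the outputs has bias at most $\eta$. ∎
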